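\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem*{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}
\sloppy

\title{Distortion of rotations in groups of real-analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setlength{\parskip}{8pt}

\begin{abstract}
We prove that irrational rotations are distorted, at any prescribed rate, in the group of real-analytic diffeomorphisms of the circle. The same holds for every analytic circle action without fixed point on a closed manifold. Moreover, every countable subgroup of $\mathrm{PSL}_2(\R)$ lies in a finitely generated group of analytic diffeomorphisms of the circle.
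\end{abstract}

\section{Introduction}

For a closed real-analytic manifold $M$, we write $\Diff^{r}(M)$ for its group of $C^{r}$ diffeomorphisms and $\Diff^{\omega}(M)$ for its group of real-analytic diffeomorphisms. If $S$ is a finite subset of a group $G$ and $g$ belongs to the subgroup generated by $S$, we write $l_{S}(g)$ for the word length of $g$. An element $g$ of infinite order is \emph{distorted} in $G$ if $l_{S}(g^{n})/n$ tends to $0$ for some finite set $S\subset G$.

Distortion is preserved by injective morphisms, which makes it a source of obstructions to group actions (see \cite{FH}). The first case to understand is that of an irrational rotation of the circle. It is undistorted in $\mathrm{PSL}_{2}(\R)$, because a distorted matrix has only roots of unity as eigenvalues. Franks and Handel \cite{FH} asked what happens in groups of homeomorphisms or diffeomorphisms. Calegari and Freedman \cite{CF} proved that irrational rotations are distorted in $\Diff^{1}(\Sp^{1})$ and in $\Diff^{\infty}(\Sp^{2})$. The smooth case on the circle was then settled by Avila.

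\begin{theo}{(Avila \cite{Avi})}
Irrational rotations are distorted in $\Diff^{\infty}(\Sp^{1})$.
\end{theo}

Militon \cite{Mil1} extended this theorem to recurrent diffeomorphisms of compact manifolds. Recently, Eynard-Bontemps and Militon \cite{EM} characterized all the distorted elements of the group of smooth diffeomorphisms of the circle.

The common idea of these works is to store a whole sequence of transformations in finitely many generators, so that each term can be read back by a word whose length is known in advance. This idea appears in a very clear form in Militon's classification of the actions of $\mathrm{Homeo}_{0}(\Sp^{1})$ on the annulus and on the torus (\cite{Mil2}, Section 4.2). There, an arbitrary sequence $(f_{n})$ of orientation-preserving circle homeomorphisms is written with words of length $O(\log n)$. This gives a uniform bound on the way any action deforms a fundamental domain. In all these constructions the terms of the sequence are stored in disjoint balls, and they are separated from each other by commutators of maps with small supports. An analytic diffeomorphism of a connected manifold which is the identity on an open set is the identity, so none of these steps is available in the analytic category. To our knowledge, the following question has remained open.

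\begin{question}\label{q:main}
Is an irrational rotation distorted in $\Diff^{\omega}(\Sp^{1})$?
\end{question}

In this article, we show that the storage idea does work for analytic diffeomorphisms, and we answer this question positively. Disjoint supports are replaced by symmetries: the $j$-th term is stored in a map which commutes with the rotation of order $2^{j}$, and which the rotation of order $2^{j+1}$ conjugates to its inverse. Centralizers of finite order rotations are used for another purpose in the last section of \cite{Mil2}, in an argument due to Mann. Infinite compositions of maps which commute with rotations of increasing orders go back to Anosov and Katok \cite{AK} (see \cite{FK} for an analytic version on odd-dimensional spheres). The maps we compose come from the finite covers of $\mathrm{PSL}_{2}(\R)$, which were used for instance by Ghys in \cite{Ghy}. The new point is that each term can be removed exactly from such a composition, and that it provides the rotations needed to remove the next one.

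The results are stated in Section 2, where the corollaries are deduced from the main theorem. Section 3 contains two relations between M\"obius maps, and Section 4 transfers them to a manifold with a circle action. The main theorem is proved in Section 5. The last section explains why the two-dimensional sphere is not covered.

\section{Statement of the results}

We identify $\Sp^{1}$ with $\R/2\pi\Z$. Let $M$ be a closed real-analytic manifold with an analytic action $(\theta,x)\mapsto R_{\theta}(x)$ of $\Sp^{1}$. We call the maps $R_{\theta}$ \emph{rotations}. The action is \emph{without fixed point} if no point is fixed by all the rotations. Examples are the circle itself, the Hopf action on an odd-dimensional sphere and, more generally, any analytic principal circle bundle. We denote by $F_{d}$ the free group of rank $d$.

\begin{theorem}\label{main}
Suppose that the action is without fixed point. There exist an integer $d$ and a sequence $(w_{j})_{j\geq0}$ of elements of $F_{d}$ with the following property. For any sequence $(\theta_{j})_{j\geq 0}$ of angles, there is a group morphism $\rho:F_{d}\rightarrow\Diff^{\omega}(M)$ such that
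$$\forall j\geq 0,\quad \rho(w_{j})=R_{\theta_{j}}.$$
For the circle acting on itself, one can take $d=19$, and the image of $\rho$ preserves the orientation.
\end{theorem}

The words do not depend on the angles. Statements of this type are known for the group of permutations of an infinite set \cite{Gal} and for several groups of homeomorphisms and smooth diffeomorphisms \cite{LM}.

Following the terminology of Cornulier's appendix to \cite{CF} and of \cite{LM}, we say that a subset $A$ of a group $G$ is \emph{strongly distorted in $G$} if there is a sequence of integers $(\ell_{j})$ such that, for any sequence $(g_{j})$ in $A$, some finite set $S\subset G$ satisfies $l_{S}(g_{j})\leq\ell_{j}$ for all $j$. We may assume that $(\ell_j)$ is positive and strictly increasing. By Theorem \ref{main}, the group of rotations is strongly distorted in $\Diff^{\omega}(M)$.

An element $g$ of infinite order is \emph{arbitrarily distorted} if, for any function $F:\N\rightarrow\N$, there is a finite set $S$ such that, for infinitely many $\ell$, some $n\geq F(\ell)$ satisfies $l_{S}(g^{n})\leq\ell$. Such an element is distorted: take $F(\ell)=\ell^{2}$, add $g$ to $S$ and use the subadditivity of $n\mapsto l_S(g^n)$. In a strongly distorted subgroup, every element $g$ of infinite order is arbitrarily distorted, as one sees by taking $g_{j}=g^{F(\ell_{j})}$. Hence we obtain the answer to Question \ref{q:main}.

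\begin{corollary}\label{cor:dist}
If the action is without fixed point and $\alpha/2\pi$ is irrational, then $R_{\alpha}$ is arbitrarily distorted in $\Diff^{\omega}(M)$. In particular, every irrational rotation of the circle is arbitrarily distorted in $\Diff^{\omega}(\Sp^{1})$.
\end{corollary}

\underline{Remark}: by the theorem of Herman and Yoccoz \cite{Yoc}, an orientation-preserving analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to a rotation. All these diffeomorphisms are therefore arbitrarily distorted in $\Diff^{\omega}(\Sp^{1})$.

The next corollary is the analytic counterpart of the uniform bound in \cite{Mil2}. A \emph{length function} on a group $G$ is a map $\mathcal{L}:G\rightarrow[0,+\infty)$ such that $\mathcal L(1)=0$, $\mathcal L(g^{-1})=\mathcal L(g)$ and $\mathcal L(gh)\leq \mathcal L(g)+\mathcal L(h)$. No continuity is required.

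\begin{corollary}
If the action is without fixed point, any length function on $\Diff^{\omega}(M)$ is bounded on the group of rotations.
\end{corollary}

\begin{proof}
Otherwise, choose angles such that $\mathcal L(R_{\theta_{j}})>j\ell_{j}$. For the corresponding set $S$, we have $\mathcal L(R_{\theta_{j}})\leq\ell_{j}\max_{S}\mathcal L$, which is absurd for large $j$.
\end{proof}

\begin{corollary}\label{cor:lie}
Let $L$ be a Lie group acting faithfully and analytically on $M$, with identity component $L_{0}$. Suppose that $L$ contains a circle subgroup which acts without fixed point, and that the conjugates of its infinitesimal generator $\xi$ span the Lie algebra of $L$. Then every compact subset of $L_{0}$ is strongly distorted in $\Diff^{\omega}(M)$, and every countable subset of $L_{0}$ lies in a finitely generated subgroup of $\Diff^{\omega}(M)$.
\end{corollary}

\begin{proof}
Choose $g_{1},\ldots,g_{e}$ in $L$ such that the vectors $\mathrm{Ad}(g_{1})\xi,\ldots,\mathrm{Ad}(g_{e})\xi$ form a basis. By the inverse function theorem, the set $V$ of the products
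$$(g_{1}R_{\alpha_{1}}g_{1}^{-1})\cdots(g_{e}R_{\alpha_{e}}g_{e}^{-1})$$
is a neighbourhood of the identity in $L_{0}$. Thus any compact subset of $L_{0}$ is contained in $V^{n}$ for some $n$. Write each term of a given sequence as a word in the $g_{p}$ and in rotations, apply Theorem \ref{main} to the list of all these rotations, and add $g_{1},\ldots,g_{e}$ to the generators. If the sequence lies in a given compact set, each term uses a fixed number of rotations, so the bound on the word lengths does not depend on the sequence.
\end{proof}

This applies to $\mathrm{O}(2n)$ acting on $\Sp^{2n-1}$, since its adjoint representation is irreducible. So every element of infinite order in $\mathrm{SO}(2n)$ is arbitrarily distorted in $\Diff^{\omega}(\Sp^{2n-1})$. It also applies to $\mathrm{PSL}_{2}(\R)$ acting on the circle, which gives the first part of the following statement.

\begin{corollary}
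Every countable subgroup of $\mathrm{PSL}_{2}(\R)$, for instance $\mathrm{PSL}_{2}(\mathbb{Q})$ or the group of rational rotations, is contained in a finitely generated subgroup of $\Diff^{\omega}(\Sp^{1})$. Moreover, $\Diff^{\omega}(\Sp^{1})$ contains continuum many pairwise non-isomorphic finitely generated groups. In particular, some of them have an unsolvable word problem.
\end{corollary}

\begin{proof}
For the second part, apply Theorem \ref{main} to all the sequences with values in $\{0,\pi\}$. The word $w_{j}$ lies in the kernel of $\rho$ exactly when $\theta_{j}=0$, so the kernels are pairwise distinct. A given countable group receives only countably many morphisms from $F_{19}$, which proves the second part. Finally, only countably many finitely generated groups have a solvable word problem.
\end{proof}

\section{Two relations between M\"obius maps}

For $s\in\R$ and $a\in\C$ with $|a|<1$, define two diffeomorphisms of the real line by
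$$\tau_{s}(t)=t+s,\qquad b_{a}(t)=t-2\Arg(1+ae^{it}),$$
where $\Arg$ is the principal argument. For $|\lambda|>|\mu|$, let
$$[\lambda,\mu]=\begin{pmatrix}\lambda&\bar\mu\\ \mu&\bar\lambda\end{pmatrix}.$$
This matrix acts on the unit circle by $\zeta\mapsto(\lambda\zeta+\bar\mu)/(\mu\zeta+\bar\lambda)$, and its positive multiples act in the same way. Under the covering $t\mapsto e^{it}$, the map $\tau_{s}$ lifts $[e^{is/2},0]$ and the map $b_{a}$ lifts $[1,a]$. We have
\begin{equation}\label{prod}
[\lambda,\mu][\lambda',\mu']=[\lambda\lambda'+\bar\mu\mu',\ \mu\lambda'+\bar\lambda\mu'],
\end{equation}
and in particular
\begin{equation}\label{sandwich}
[e^{is/2},0]\,[\lambda,\mu]\,[e^{is/2},0]=[e^{is}\lambda,\mu].
\end{equation}

To pass from matrices to maps of the line, we use the following fact. Suppose that two families of lifts depend continuously on $a$ in a disc centered at $0$, that they lift the same M\"obius map for each $a$, and that they agree for $a=0$. Then they agree for all $a$. This gives the first of the two relations below, and the second one follows from the definitions:
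\begin{equation}\label{basic}
b_{a}^{-1}=b_{-a},\qquad \tau_{-s}\,b_{a}\,\tau_{s}=b_{e^{is}a}.
\end{equation}

The first lemma recovers $b_{a}$ from its square. It is essential that the translations involved depend only on $|a|$.

\begin{lemma}\label{root}
There are real-analytic functions $\varphi$ and $\chi$, defined near $0\in\R$, such that for $a$ small and $y=|a|^{2}$,
$$b_{a}=\tau_{\chi(y)}\,b_{a}^{2}\,\tau_{\varphi(y)}\,b_{a}^{2}\,\tau_{\chi(y)}.$$
\end{lemma}

\begin{proof}
By (\ref{prod}), we have $[1,a]^{2}=[1+y,2a]$ and, for any real $\psi$,
$$[1+y,2a]\,[e^{i\psi},0]\,[1+y,2a]=[\Lambda(y,\psi),\ 4(1+y)\,a\cos\psi],$$
where $\Lambda(y,\psi)=(1+y)^{2}e^{i\psi}+4ye^{-i\psi}$. Consider the equation
$$|\Lambda(y,\psi)|=4(1+y)\cos\psi .$$
For $y=0$ it reads $1=4\cos\psi$, and $\psi_{0}=\arccos(1/4)$ is a simple root. The implicit function theorem provides an analytic solution $\psi(y)$ with $\psi(0)=\psi_{0}$. Write $\Lambda(y,\psi(y))=|\Lambda(y,\psi(y))|\,e^{-i\chi(y)}$, where $\chi$ is analytic and $\chi(0)=-\psi_{0}$, and put $\varphi=2\psi$.

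The matrix product above is then a positive multiple of $[e^{-i\chi(y)},a]$. By (\ref{sandwich}), the two sides of the required relation lift the same M\"obius map. For $a=0$ both are the identity, since $2\chi(0)+\varphi(0)=0$.
\end{proof}

The second lemma goes the other way: it produces translations from maps $b_{a}$ with $|a|$ fixed. It is a form of the classical fact that the holonomy around a hyperbolic rhombus is a rotation.

\begin{lemma}\label{rhombus}
There are real-analytic functions $\gamma_{1},\ldots,\gamma_{4}$, defined near $0\in\R^{2}$, such that for $a\in\C$ and $u\in\R$ small and $y=|a|^{2}$,
$$\tau_{yu}=b_{a_{1}}b_{a_{2}}b_{a_{3}}b_{a_{4}},\qquad\text{where } a_{l}=e^{i\gamma_{l}(y,u)}a.$$
\end{lemma}

\begin{proof}
Let $\gamma\in\R$, $a'=e^{i\gamma}a$ and $\beta=\Arg(1+ye^{i\gamma})$. By (\ref{prod}),
$$[1,a][1,a']=[1+ye^{i\gamma},a+a'],\qquad [1,a'][1,a]=[1+ye^{-i\gamma},a+a'].$$
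Using (\ref{sandwich}) and then (\ref{basic}), we obtain
$$b_{a}b_{a'}=\tau_{2\beta}\,b_{a'}b_{a}\,\tau_{2\beta}=\tau_{4\beta}\,b_{e^{2i\beta}a'}\,b_{e^{2i\beta}a},$$
that is,
$$\tau_{4\beta}=b_{a}\,b_{a'}\,b_{-e^{2i\beta}a}\,b_{-e^{2i\beta}a'}.$$
The function $4\beta/y$ of $(y,\gamma)$ extends analytically across $y=0$, where it equals $4\sin\gamma$. Hence the equation $4\beta/y=u$ has an analytic solution $\gamma(y,u)$ near $(0,0)$. It suffices to take
$$\gamma_{1}=0,\qquad\gamma_{2}=\gamma,\qquad\gamma_{3}=\pi+\frac{yu}{2},\qquad\gamma_{4}=\gamma+\pi+\frac{yu}{2}.$$
\end{proof}

We now fix constants $r\in(0,1)$ and $C\geq2\pi$ with the following properties:
\begin{itemize}
\item both lemmas hold for $|a|^{2}<r$ and $|u|<r$;
\item the functions $\varphi$, $\chi$ and $\gamma_{l}$ extend holomorphically to the complex domain $\{|y|<r,\ |u|<r\}$, and are bounded by $C$ there.
\end{itemize}

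\section{Diffeomorphisms which preserve the orbits}

From now on, the circle action on $M$ is without fixed point.

\subsection{Equivariant functions}

A function $c:M\rightarrow\C$ has \emph{weight} $k$ if $c(R_{\theta}(x))=e^{ik\theta}c(x)$ for all $x$ and $\theta$. It is \emph{invariant} if it has weight $0$.

\begin{lemma}\label{sigma}
There exist integers $m,q\geq1$ and analytic functions $\sigma_{1},\ldots,\sigma_{m}$ of weight $q$ such that $|\sigma_{1}|^{2}+\cdots+|\sigma_{m}|^{2}=1$.
\end{lemma}

\begin{proof}
The manifold $M$ embeds analytically in a Euclidean space \cite{Gra}. As the orbit of a point $x$ is not reduced to $x$, some real-valued analytic function $f$ is not constant on it. Then, for some $k\geq1$, the function
$$x'\mapsto\int_{0}^{2\pi}f(R_{\theta}(x'))\,e^{-ik\theta}\,d\theta$$
does not vanish at $x$. It is analytic and has weight $k$. By compactness, finitely many such functions have no common zero. Replace them by suitable powers, so that they have the same weight. Then divide them by the square root of the sum of their squared moduli, which is a positive invariant analytic function.
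\end{proof}

We fix such a map $\sigma=(\sigma_{1},\ldots,\sigma_{m})$. For $M=\Sp^{1}$, we take $m=q=1$ and $\sigma(x)=e^{ix}$. This is the only case needed for Question \ref{q:main}.

\subsection{M\"obius maps along the orbits}

For a function $u:M\rightarrow\R$, let $R_{u}$ be the map $x\mapsto R_{u(x)}(x)$. If $u$ and $v$ are invariant, then $R_{u}R_{v}=R_{u+v}$. In particular, $R_u$ is an analytic diffeomorphism when $u$ is invariant and analytic. For an analytic function $c$ of weight $k\geq1$ with $|c|<1$, we put
$$B_{c}=R_{u},\qquad\text{where } u=-\frac{2}{k}\Arg(1+c).$$

\begin{lemma}\label{fibred}
Let $c$ be an analytic function of weight $k\geq1$ with $|c|^{2}<r$.
\begin{enumerate}
\item The map $B_{c}$ is an analytic diffeomorphism. It commutes with $R_{2\pi/k}$, and $R_{\pi/k}^{-1}B_{c}^{-1}R_{\pi/k}=B_{c}$.
\item We have $B_{c}=R_{\chi(|c|^{2})/k}\;B_{c}^{2}\;R_{\varphi(|c|^{2})/k}\;B_{c}^{2}\;R_{\chi(|c|^{2})/k}$.
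\item If $u$ is an invariant real-valued analytic function with $|u|<r$, then
$$R_{|c|^{2}u/k}=B_{c_{1}}B_{c_{2}}B_{c_{3}}B_{c_{4}},\qquad\text{where } c_{l}=e^{i\gamma_{l}(|c|^{2},u)}c.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in M$, define $\pi_{x}:\R\rightarrow M$ by $\pi_{x}(t)=R_{t/k}(x)$. As $c(\pi_{x}(t))=e^{it}c(x)$, we have
$$B_{c}\circ\pi_{x}=\pi_{x}\circ b_{c(x)}.$$
Likewise, $R_{v/k}\circ\pi_{x}=\pi_{x}\circ\tau_{v(x)}$ for any invariant function $v$. Since $\pi_{x}(0)=x$, each relation of Section 3 with $a=c(x)$ gives the corresponding relation at the point $x$.

Thus (\ref{basic}) gives $B_{c}^{-1}=B_{-c}$ and $R_{-s/k}B_{c}R_{s/k}=B_{e^{is}c}$. The first statement follows by taking $s=2\pi$ and $s=\pi$. The other two statements come from Lemmas \ref{root} and \ref{rhombus}.
\end{proof}

\subsection{Infinite compositions}

For $\kappa>1$, let $\Omega_{\kappa}$ be the set of points $(z,w)\in\C^{m}\times\C^{m}$ all of whose coordinates have modulus less than $\kappa$. A map $f:M\rightarrow M$ has \emph{type} $(\kappa,\eta)$ if $f=R_{u}$, where $u$ is real-valued and
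$$u(x)=U\big(\sigma(x),\overline{\sigma(x)}\big)$$
for a holomorphic function $U$ on $\Omega_{\kappa}$ with $|U|\leq\eta$.

\begin{lemma}\label{infinite}
There exists $\delta\in(0,1)$ with the following property. If $f_{n}$ has type $(3,2^{-n-1}\delta)$ for each $n\geq0$, then, for each $j$, the maps $f_{n}\circ\cdots\circ f_{j+1}\circ f_{j}$ converge uniformly, as $n\rightarrow+\infty$, to an analytic diffeomorphism of $M$ isotopic to the identity.
\end{lemma}

\begin{proof}
The map $(\sigma,\bar\sigma)$ takes its values in a compact subset of $\Omega_{2}$. By the Cauchy estimates, maps of type $(2,\delta)$ are $C^{1}$-close to the identity when $\delta$ is small. Choose $\delta$ so that they are all diffeomorphisms isotopic to the identity, and so that $e^{q\delta}\leq3/2$. These diffeomorphisms are analytic, and so are their inverses.

Let $U_{n}$ be the holomorphic function associated to $f_{n}$. On $\Omega_{2}$, define $V_{j}=U_{j}$ and, for $n\geq j$,
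$$V_{n+1}(z,w)=V_{n}(z,w)+U_{n+1}\big(e^{iqV_{n}(z,w)}z,\ e^{-iqV_{n}(z,w)}w\big).$$
By induction, $|V_{n}|\leq\sum_{e=j}^{n}2^{-e-1}\delta\leq\delta$. Hence the argument of $U_{n+1}$ lies in $\Omega_{3}$, and $V_{n+1}$ is well defined and holomorphic. As the functions $\sigma_{p}$ have weight $q$, we have $f_{n}\circ\cdots\circ f_{j}=R_{V_{n}(\sigma,\bar\sigma)}$. Finally, $|V_{n+1}-V_{n}|\leq2^{-n-2}\delta$. So the sequence $(V_{n})$ converges uniformly on $\Omega_{2}$, and the compositions converge to a map of type $(2,\delta)$.
\end{proof}

\section{Proof of the main theorem}

Here is an outline of the proof. Apart from finitely many explicit maps, each generator is an infinite composition $H=\cdots f_{2}f_{1}f_{0}$, where $f_{j}=B_{c}$ for a function $c$ of weight $2^{j}q$. A suitable rotation $T_{0}$ commutes with $f_{1},f_{2},\ldots$ and conjugates $f_{0}$ to its inverse, so a commutator of $T_{0}$ with $H$ is equal to $f_{0}^{2}$. Lemma \ref{root} then gives $f_{0}$, provided that two auxiliary maps are known, and we can remove $f_{0}$ from $H$. The auxiliary maps depend only on the modulus of $c$, so the argument of $c$ is free to carry information. By Lemma \ref{rhombus}, we can use it to store the rotation $R_{\theta_{0}}$, together with the rotation $T_{1}$ and the auxiliary maps needed at the next step. The procedure is then repeated.

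\subsection{The maps used at level $j$}

Let $\mathcal{A}$ be the real algebra of bounded holomorphic functions on the polydisc $\{y\in\C^{m}:\ |y_{p}|<9\text{ for all }p\}$ which are real at real points. We give it the supremum norm. An element $v\in\mathcal{A}$ defines the invariant real-valued analytic function $v(|\sigma_{1}|^{2},\ldots,|\sigma_{m}|^{2})$ on $M$, which we also denote by $v$. If $v_{1}$ and $v_{2}$ have norm less than $r$, then $\varphi(v_{1})$, $\chi(v_{1})$ and $\gamma_{l}(v_{1},v_{2})$ belong to $\mathcal{A}$ and have norm at most $C$.

For $j\geq0$, let $N_{j}=2^{j}$ and $k_{j}=qN_{j}$. Choose $\varepsilon_{j}>0$ such that
\begin{equation}\label{eps}
\varepsilon_{j}^{2}\,9^{N_{j}}<r\qquad\text{and}\qquad 4e^{C}3^{N_{j}}\varepsilon_{j}\leq2^{-j-1}\delta .
\end{equation}
For $1\leq p\leq m$, the function $c_{p,j}=\varepsilon_{j}\sigma_{p}^{N_{j}}$ has weight $k_{j}$. Its squared modulus is defined by the element $\varepsilon_{j}^{2}y_{p}^{N_{j}}$ of $\mathcal{A}$, whose norm is less than $r$. For $v\in\mathcal{A}$ with $\|v\|\leq C$, we put
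$$f_{p,j}(v)=B_{e^{iv}c_{p,j}}.$$

\begin{lemma}\label{small}
The diffeomorphism $f_{p,j}(v)$ has type $(3,2^{-j-1}\delta)$.
\end{lemma}

\begin{proof}
It is associated to the function
$$U(z,w)=\frac{i}{k_{j}}\Big(\log\big(1+\varepsilon_{j}z_{p}^{N_{j}}e^{iv}\big)-\log\big(1+\varepsilon_{j}w_{p}^{N_{j}}e^{-iv}\big)\Big),$$
where $v$ is evaluated at $(z_{1}w_{1},\ldots,z_{m}w_{m})$. On $\Omega_{3}$, the two terms added to $1$ have modulus at most $e^{C}3^{N_{j}}\varepsilon_{j}$, which is less than $1/2$. We conclude with (\ref{eps}) and the inequality $|\log(1+\zeta)|\leq2|\zeta|$, valid for $|\zeta|\leq1/2$.
\end{proof}

\begin{lemma}\label{produce}
For each $j$, there is an integer $K_{j}\geq1$ with the following property. For any $v\in\mathcal{A}$ with $\|v\|\leq C$, there exist elements $v_{p,l}\in\mathcal{A}$ of norm at most $C$ such that
$$R_{v}=\Big(\prod_{p=1}^{m}\prod_{l=1}^{4}f_{p,j}(v_{p,l})\Big)^{K_{j}},$$
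where the factors are written from left to right in lexicographic order.
\end{lemma}

\begin{proof}
Any monomial of degree $mN_{j}$ in $y_{1},\ldots,y_{m}$ is divisible by some $y_{p}^{N_{j}}$. Hence there are real polynomials $P_{1},\ldots,P_m$ such that
$$\sum_{p=1}^{m}P_{p}\,y_{p}^{N_{j}}=(y_{1}+\cdots+y_{m})^{mN_{j}}.$$
The right-hand side defines the constant function $1$ on $M$. Choose $K_{j}$ so that $k_{j}C\|P_{p}\|<r\varepsilon_{j}^{2}K_{j}$ for every $p$. Given $v$, let
$$u_{p}=\frac{k_{j}\,v\,P_{p}}{\varepsilon_{j}^{2}K_{j}},\qquad v_{p,l}=\gamma_{l}\big(\varepsilon_{j}^{2}y_{p}^{N_{j}},u_{p}\big).$$
Then $\|u_{p}\|<r$ and $\|v_{p,l}\|\leq C$. By the third statement of Lemma \ref{fibred},
$$\prod_{l=1}^{4}f_{p,j}(v_{p,l})=R_{vP_{p}y_{p}^{N_{j}}/K_{j}}.$$
The product of these maps over $p$ is $R_{v/K_{j}}$.
\end{proof}

The \emph{auxiliary maps of level $j$} are the $2m+1$ diffeomorphisms
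$$T_{j}=R_{\pi/k_{j}},\qquad\Phi_{p,j}=R_{\varphi(|c_{p,j}|^{2})/k_{j}},\qquad X_{p,j}=R_{\chi(|c_{p,j}|^{2})/k_{j}}\qquad(1\leq p\leq m).$$
Each of them is of the form $R_{v}$ with $v\in\mathcal{A}$ and $\|v\|\leq C$. None of the choices made so far involves the angles $\theta_{j}$.

\subsection{The generators}

Fix a sequence $(\theta_{j})_{j\geq0}$ in $[0,2\pi)$. For each $j$, consider the list
$$(E_{0,j},E_{1,j},\ldots,E_{2m+1,j})=(R_{\theta_{j}},\ T_{j+1},\ \Phi_{1,j+1},\ldots,\Phi_{m,j+1},\ X_{1,j+1},\ldots,X_{m,j+1}).$$
Let $I$ be the set of triples $\iota=(\nu,p,l)$ with $0\leq\nu\leq2m+1$, $1\leq p\leq m$ and $1\leq l\leq4$. We apply Lemma \ref{produce} at level $j$ to each map of the list. This gives, for each $\iota=(\nu,p,l)$, a diffeomorphism $g_{\iota,j}$ of the form $f_{p,j}(v)$ with $\|v\|\leq C$, such that
\begin{equation}\label{E}
E_{\nu,j}=\Big(\prod_{p=1}^{m}\prod_{l=1}^{4}g_{(\nu,p,l),j}\Big)^{K_{j}}.
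\end{equation}
By Lemmas \ref{small} and \ref{infinite}, the limits
$$H_{\iota,j}=\lim_{n\rightarrow+\infty}g_{\iota,n}\circ\cdots\circ g_{\iota,j+1}\circ g_{\iota,j}$$
are analytic diffeomorphisms. They satisfy
\begin{equation}\label{strip}
H_{\iota,j+1}=H_{\iota,j}\,g_{\iota,j}^{-1}.
\end{equation}

\begin{lemma}\label{extract}
For $\iota=(\nu,p,l)$ and $j\geq0$, let $Q_{\iota,j}=T_{j}^{-1}H_{\iota,j}^{-1}T_{j}H_{\iota,j}$. Then
$$g_{\iota,j}=X_{p,j}\,Q_{\iota,j}\,\Phi_{p,j}\,Q_{\iota,j}\,X_{p,j}.$$
\end{lemma}

\begin{proof}
For $n>j$, the rotation $T_{j}$ is the $2^{n-j-1}$-th power of $R_{2\pi/k_{n}}$. By the first statement of Lemma \ref{fibred}, it commutes with $g_{\iota,n}$. Passing to the limit, we see that it commutes with $H_{\iota,j+1}$. Using (\ref{strip}) and the same statement again, we obtain
$$Q_{\iota,j}=T_{j}^{-1}g_{\iota,j}^{-1}T_{j}\,g_{\iota,j}=g_{\iota,j}^{2}.$$
Now $g_{\iota,j}=B_{c}$ for a function $c$ of weight $k_{j}$ with $|c|=|c_{p,j}|$. The second statement of Lemma \ref{fibred} gives the formula.
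\end{proof}

\subsection{The words}

Let $d=|I|+2m+1=8m^{2}+10m+1$, so that $d=19$ when $m=1$. We denote the free generators of $F_{d}$ by
$$\mathbf{h}_{\iota,0}\quad(\iota\in I),\qquad\mathbf{t}_{0},\qquad\mathbf{f}_{p,0},\ \mathbf{x}_{p,0}\quad(1\leq p\leq m).$$
Suppose that the words $\mathbf{h}_{\iota,j}$, $\mathbf{t}_{j}$, $\mathbf{f}_{p,j}$ and $\mathbf{x}_{p,j}$ have been defined. For $\iota=(\nu,p,l)$, put
\begin{align*}
\mathbf{q}_{\iota,j}&=\mathbf{t}_{j}^{-1}\,\mathbf{h}_{\iota,j}^{-1}\,\mathbf{t}_{j}\,\mathbf{h}_{\iota,j},
&\mathbf{g}_{\iota,j}&=\mathbf{x}_{p,j}\,\mathbf{q}_{\iota,j}\,\mathbf{f}_{p,j}\,\mathbf{q}_{\iota,j}\,\mathbf{x}_{p,j},\\
\mathbf{h}_{\iota,j+1}&=\mathbf{h}_{\iota,j}\,\mathbf{g}_{\iota,j}^{-1},
&\mathbf{e}_{\nu,j}&=\Big(\prod_{p=1}^{m}\prod_{l=1}^{4}\mathbf{g}_{(\nu,p,l),j}\Big)^{K_{j}},
\end{align*}
and then
$$w_{j}=\mathbf{e}_{0,j},\qquad\mathbf{t}_{j+1}=\mathbf{e}_{1,j},\qquad\mathbf{f}_{p,j+1}=\mathbf{e}_{1+p,j},\qquad\mathbf{x}_{p,j+1}=\mathbf{e}_{1+m+p,j}.$$
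These words depend only on $m$ and on the integers $K_{j}$. In particular, they do not depend on the angles.

\begin{proof}[Proof of Theorem \ref{main}]
Given the angles, define $\rho:F_{d}\rightarrow\Diff^{\omega}(M)$ by requiring that the following equalities hold for $j=0$:
\begin{equation}\label{ind}
\rho(\mathbf{h}_{\iota,j})=H_{\iota,j},\qquad\rho(\mathbf{t}_{j})=T_{j},\qquad\rho(\mathbf{f}_{p,j})=\Phi_{p,j},\qquad\rho(\mathbf{x}_{p,j})=X_{p,j}.
\end{equation}
Suppose that (\ref{ind}) holds for some $j$. By Lemma \ref{extract}, we have $\rho(\mathbf{g}_{\iota,j})=g_{\iota,j}$. Then (\ref{strip}) gives $\rho(\mathbf{h}_{\iota,j+1})=H_{\iota,j+1}$, and (\ref{E}) gives $\rho(\mathbf{e}_{\nu,j})=E_{\nu,j}$. For $\nu\geq1$, these are the remaining equalities of (\ref{ind}) for $j+1$. For $\nu=0$, we obtain $\rho(w_{j})=R_{\theta_{j}}$. By induction, this holds for every $j$.

Finally, the images of the generators are isotopic to the identity. When $M$ is the circle, they therefore preserve the orientation.
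\end{proof}

\section{Case of the two-dimensional sphere}

The absence of fixed points was used in Lemma \ref{sigma}, and through it in Lemma \ref{produce}. Our method needs this hypothesis, because all the diffeomorphisms we construct preserve each orbit of the circle.

Indeed, consider the rotations of $\Sp^{2}$ about an axis, and a finitely generated group of orientation-preserving diffeomorphisms which preserve each parallel. This group fixes the poles, and its derivatives at a pole are rotations of the tangent plane. We obtain a morphism onto a finitely generated abelian group, under which an irrational rotation has an image of infinite order. Hence an irrational rotation is undistorted in such a group. We do not know how to overcome this difficulty, and the analytic version of the theorem of Calegari and Freedman on $\Sp^{2}$ is not settled here.

\begin{question}
Is an irrational rotation of $\Sp^{2}$ distorted in $\Diff^{\omega}(\Sp^{2})$?
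\end{question}

On the circle itself, our results say nothing about analytic diffeomorphisms with irrational rotation number which are not analytically conjugate to a rotation. An analytic version of the characterization in \cite{EM} would have to deal with them.

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov, A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{Avi} A. Avila, \emph{Distortion elements in $\mathrm{Diff}^{\infty}(\R/\Z)$}, arXiv:0808.2334.

\bibitem{CF} D. Calegari, M. H. Freedman, \emph{Distortion in transformation groups}, with an appendix by Y. de Cornulier, Geom. Topol. 10 (2006), 267--293.

\bibitem{EM} H. Eynard-Bontemps, E. Militon, \emph{Almost reducibility, distortion and local perfection for diffeomorphisms of one-manifolds}, arXiv:2507.13770.

\bibitem{FK} B. Fayad, A. Katok, \emph{Analytic uniquely ergodic volume-preserving maps on odd spheres}, Comment. Math. Helv. 89 (2014), 963--977.

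\bibitem{FH} J. Franks, M. Handel, \emph{Distortion elements in group actions on surfaces}, Duke Math. J. 131 (2006), 441--468.

\bibitem{Gal} F. Galvin, \emph{Generating countable sets of permutations}, J. London Math. Soc. 51 (1995), 230--242.

\bibitem{Ghy} \'E. Ghys, \emph{Prolongements des diff\'eomorphismes de la sph\`ere}, Enseign. Math. 37 (1991), 45--59.

\bibitem{Gra} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958), 460--472.

\bibitem{LM} F. Le Roux, K. Mann, \emph{Strong distortion in transformation groups}, Bull. London Math. Soc. 50 (2018), 46--62.

\bibitem{Mil1} E. Militon, \emph{\'El\'ements de distorsion du groupe des diff\'eomorphismes isotopes \`a l'identit\'e d'une vari\'et\'e compacte}, arXiv:1005.1765.

\bibitem{Mil2} E. Militon, \emph{Actions of the group of homeomorphisms of the circle on surfaces}, arXiv preprint, November 2012.

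\bibitem{Yoc} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 333--359.

\end{thebibliography}

\end{document}
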